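\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,yhmath}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[subsection]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{MainThm}{Theorem}
\newtheorem{MainCor}[MainThm]{Corollary}
\renewcommand{\theMainThm}{\Alph{MainThm}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
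\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\h}[1]{\widehat{#1}}
\newcommand{\wU}{\wideparen{U}}
\newcommand{\be}{\begin{enumerate}[(a)]}
\newcommand{\ee}{\end{enumerate}}
\DeclareMathOperator{\Dim}{Dim}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Non-holonomic irreducible locally analytic representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a connected reductive group over a $p$-adic field $F$, and let $d$ and $d_0$ be the dimensions of the flag varieties of $\G$ and of a minimal Levi subgroup. When $d_0\geq 2$, we construct an absolutely irreducible admissible locally analytic representation of $\G(F)$ of canonical dimension $d+d_0-1$. So the dimension of an irreducible admissible representation is not bounded by that of the flag variety. For a compact group with reductive Lie algebra and $d\geq 2$, we show that the best possible bound is $2d-1$. The construction uses approximation by conjugation in a completed enveloping algebra.
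\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $F$ be a finite extension of $\Q_p$, let $\G$ be a connected reductive group over $F$, and write $d_\G$ for the dimension of the flag variety of $\G_{\overline F}$. Schneider and Teitelbaum \cite{ST} attached a \emph{canonical dimension} $\Dim V$ to each admissible locally $F$-analytic representation $V$ of $\G(F)$. It plays the role of the Gelfand--Kirillov dimension, and we call $V$ \emph{holonomic} if $\Dim V\leq d_\G$. Every irreducible admissible representation of a real reductive group satisfies the corresponding inequality. The problem addressed here is whether every topologically irreducible admissible locally analytic representation is holonomic. The answer is no.

\begin{MainThm}\label{ThmA}
Let $\mathbb L$ be a minimal Levi $F$-subgroup of $\G$ and suppose that $d_{\mathbb L}\geq 2$. Then, over a suitable finite extension of $F$, the group $\G(F)$ has an absolutely irreducible admissible locally $F$-analytic representation $V$ with an infinitesimal character such that
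\[\Dim V=d_\G+d_{\mathbb L}-1.\]
\end{MainThm}

There is no restriction on $p$. The theorem applies to every non-split inner form of $\GL_n$ with $n\geq 3$. By restriction of scalars, it also applies to the locally $\Q_p$-analytic representations of any group that is not quasi-split, provided that $F\neq\Q_p$. For compact groups we find the exact bound.

\begin{MainThm}\label{ThmB}
Let $G$ be a compact locally $F$-analytic group whose Lie algebra is reductive, with flag variety of dimension $d\geq 1$.
\be
\item Every topologically irreducible admissible locally $F$-analytic representation of $G$ has canonical dimension at most $2d-1$.
\item If $d\geq 2$, this bound is attained by an absolutely irreducible representation over a finite extension of $F$.
\ee
In particular, all irreducible admissible representations of $G$ are holonomic if and only if $d=1$.
\end{MainThm}

It follows that the tensor product theorem fails in this setting.

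\begin{MainCor}\label{CorC}
Let $G$ be the group of elements of reduced norm $1$ in the quaternion division algebra over $F$. Then $G\times G$ has an absolutely irreducible admissible locally $F$-analytic representation which is not the completed tensor product of two admissible representations of $G$.
\end{MainCor}

The bound $\Dim V\leq 2d_\G$ for representations with an infinitesimal character is due to Schmidt and Strauch \cite[Proposition 7.2]{SS} under some hypotheses, and to Dospinescu, Pa\v sk\=unas and Schraen \cite[Theorem 6.1]{DPS} in general. The latter authors show that it is strict for the locally $\Q_p$-analytic vectors of an admissible Banach representation, and they ask whether $d_\G$ is the true bound in that case. Sorgdrager \cite{Sorg} proved this for $\GL_2(F)$ and for the quaternion units over $F$ when $p>2$; see also \cite{Zhao}. Theorem \ref{ThmA} gives the quaternion units an irreducible locally $\Q_p$-analytic representation of dimension $2[F:\Q_p]-1$ when $F\neq\Q_p$, so irreducibility cannot replace the Banach hypothesis in Sorgdrager's theorem. Fu \cite{Fu} constructed irreducible \emph{Banach} representations of large dimension for the quaternion units over $\Q_p$, but their locally analytic vectors have infinite length. We know of no earlier non-holonomic irreducible admissible locally analytic representation of a reductive group. Our results do not answer the Banach question of \cite{DPS}, and Theorem \ref{ThmA} says nothing about quasi-split groups.

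The algebraic precedents are the non-holonomic simple modules of Stafford \cite{Staff} and of Bernstein and Lunts \cite{BL}. The completion of a simple module may acquire new submodules, and we do not use those constructions.

\subsection{Summary of the paper}
\subsubsection{Section 2} Let $A$ be a generic central reduction of a semisimple enveloping algebra, and let $A_n$ be its Banach completions. We study the module $A_n/A_n(h-c)$, where $h$ is a regular integral element of the Cartan subalgebra and $c$ is a generic scalar. This module has many endomorphisms, and Theorem \ref{Bimodule} shows that no proper non-zero submodule is stable under all of them.

\subsubsection{Section 3} If $h$ is instead a $p$-adic coweight with rationally independent coordinates, then all submodules of $A_n^2/A_n^2(h-c)$ are graded by the root lattice. We play these two cases against each other, in the way that Anosov and Katok \cite{AK} play rational rotations against irrational ones. Using the Baire category form of their method, due to Fathi and Herman \cite{FH}, we prove in Theorem \ref{MainLie} that a generic limit of conjugates $u(h-c)u^{-1}$, with $u\in\GL_2(A)$, presents a simple coadmissible module of dimension $2d-1$. The main work lies in choosing $u$ uniformly over a compact set of possible relations.

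\subsubsection{Section 4} We induce this module to the distribution algebra. A description of base change between crossed products, due to Ardakov and Wadsley \cite{AW23}, shows that all non-zero coadmissible subquotients of the induced module have the same dimension. This forces an irreducible subquotient to exist, and the main results follow.

\subsection{Conventions and notation}
The coefficient field $K$ is a finite extension of $F$, with ring of integers $R$, uniformiser $\pi$ and $|p|=1/p$. Modules are left modules, and elements of free modules are row vectors. Submodules of a finitely generated module over a Noetherian Banach algebra are closed, and we use this without comment.

For a compact locally $F$-analytic group $H$, we write $D(H)$ for its algebra of $K$-valued locally $F$-analytic distributions. We use the theory of coadmissible modules from \cite[\S 3, \S 6, \S 8]{ST}. Given a Fr\'echet--Stein presentation $\varprojlim S_n$ and a coadmissible module $M$, we write $M_n$ for its base change to $S_n$. The canonical dimension of a coadmissible $D(H)$-module is
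\[\Dim \cM:=\dim H-\min\{j:\Ext^j_{D(H)}(\cM,D(H))\neq 0\},\]
and that of an admissible representation $V$ is the canonical dimension of its dual $V'$.

Let $\cL$ be a lattice in a finite dimensional Lie algebra $\fg$ over $K$. For large $n$ we put $U_n=U_n(\fg):=\h{U(p^n\cL)}[1/p]$, with norm $\|\cdot\|_n$, and $\wU(\fg):=\varprojlim U_n$. The rings $U_n$ are Auslander regular and the maps $U_{n+1}\to U_n$ are flat. The dimension of a finitely generated $U_n$-module $N$ is defined as above. It equals the dimension of the support of the reduction $N^\circ/\pi N^\circ$ of a finitely generated lattice $N^\circ$, this reduction being a module over a polynomial ring; see \cite[Theorem 3.3]{AW13} or \cite[Proposition 3.5]{DPS}. When $\Dim N\leq\delta$, let $e_\delta(N)$ be the number of $\delta$-dimensional geometric components of this support, counted with multiplicity. It is independent of $N^\circ$ and additive in exact sequences. We call $N$ \emph{pure} if all its non-zero submodules have the same dimension.

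\section{Central reductions of affinoid enveloping algebras}

\subsection{Generic parameters}\label{Generic}
\textbf{Until the end of \S\ref{Conj}, $\fg$ is a split semisimple Lie algebra over $K$ of rank $r\geq 2$.} Let $\ft$ be a split Cartan subalgebra, with roots $\Phi=\Phi^+\sqcup\Phi^-$, root lattice $Q$ and Weyl group $W$, and let $d:=|\Phi^+|$. For a subring $S$ of $K$ we put $\ft_S:=\Hom(Q,S)\subseteq\ft$. The height function on $Q$ is an element $h_1$ of $\ft_\Z$. We take $\cL$ to be the Lie algebra of the adjoint Chevalley group over $R$; it is spanned by $\ft_\Z$ and the root vectors $e_\gamma$. We also fix a norm $|\cdot|$ on $Q\otimes\mathbb R$ such that $|\gamma|\leq 1$ for all $\gamma\in\Phi$.

For $\lambda\in\ft^\ast$, let $\chi_\lambda$ be the infinitesimal character of the Verma module of highest weight $\lambda-\rho$, and let
\[A=A^\lambda:=U(\fg)/U(\fg)\ker\chi_\lambda.\]
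This algebra is $Q$-graded. For a $Q$-graded vector space $N$ and a subset $\Sigma\subseteq Q$ we write $N_\Sigma:=\bigoplus_{\mu\in\Sigma}N_\mu$.

\begin{defn}
A pair $(\lambda,c)\in\ft^\ast\times K$ is \emph{generic} if $\lambda(\eta)\notin\Q_p$ for every non-zero $\eta\in\ft_\Q$, and $c\notin\Q_p+\lambda(\ft_{\Q_p})$.
\end{defn}

Generic pairs exist when $[K:\Q_p]\geq r+2$. They remain generic after translation by $(Q\otimes\Q)\times\Q$. \textbf{We fix a generic pair $(\lambda,c)$ until the end of \S\ref{Conj}.}

The following form of the Casselman--Osborne lemma \cite{CO} holds for any split reductive $\fg$ and any $\lambda$.

\begin{lem}\label{CassOsb}
Let $\fl\oplus\fu$ be a parabolic subalgebra containing the Borel subalgebra of a positive system $\Psi$, and let $\rho_\Psi$ be the half-sum of $\Psi$. If $\eta\in\ft$ is central in the Levi factor $\fl\supseteq\ft$, then
\[\prod_{w\in W}\bigl(\eta+\rho_\Psi(\eta)-\lambda(w\eta)\bigr)\in A^\lambda\fu.\]
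\end{lem}
\begin{proof}
Write $\prod_w(X-w\eta)=\sum_j\sigma_jX^j$. Each $\sigma_j\in \Sym(\ft)^W$ corresponds to some $\zeta_j\in Z(\fg)$ under the Harish-Chandra isomorphism, and $\zeta_j$ is congruent modulo $U(\fg)\fu$ to some $\zeta_j'\in Z(\fl)$. The element $\sum_j(\eta+\rho_\Psi(\eta))^j\zeta'_j$ of $Z(\fl)$ kills the highest weight vector of every Verma module for $\Psi$, so it is zero.
\end{proof}

We need some identities in $A$ with control on both degrees and denominators. Let $\cF_k\subset A$ be the $R$-span of the elements $p^{-k}\xi_1\cdots\xi_j$ with $0\leq j\leq k$ and $\xi_i\in\cL$. Then $\cF_k\cF_l\subseteq\cF_{k+l}$ and $\bigcup_k\cF_k=A$.

\begin{lem}\label{Bezout}
There is an integer $C$ such that the following hold for all $L\geq 1$.
\be
\item For every $h\in\ft_\Z$, every $t\in c+\Z$ and each sign,
\[1\in A(h-t)+\sum_{\gamma\in\Phi^\pm}\cF_{CL}\,e_\gamma^L.\]
\item For every root $\alpha$, we have $1\in\sum_{\gamma\neq\pm\alpha}\cF_{CL}\,e_\gamma^L$.
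\ee
\end{lem}
\begin{proof}
Implied constants will depend only on $\fg$, $\lambda$ and $c$. For $0\neq\eta\in\ft_\Z$, put $\Phi_\eta:=\{\gamma\in\Phi:\eta(\gamma)>0\}$ and $s_\eta:=\sum_{\gamma\in\Phi_\eta}\eta(\gamma)$. An \emph{$\eta$-word} is a product of root vectors $e_\gamma$ with $\gamma\in\Phi_\eta$, and its \emph{degree} is the value of $\eta$ on its weight. In an $\eta$-word $y$ of degree at least $s_\eta L$, some $e_\gamma$ occurs at least $L$ times. Moving these factors to the right changes $y$ by an integral combination of shorter $\eta$-words of the same degree. By induction on the length,
\begin{equation}\label{Words}
y\in\sum_{\gamma\in\Phi_\eta}\cF_k\,e_\gamma^L\quad\mbox{if $y$ has length at most $k$ and degree at least $s_\eta L$.}
\end{equation}

(a) Let $P_h(X):=\prod_w(X\pm\rho(h)-\lambda(wh))$. By Lemma \ref{CassOsb}, $h\mapsto P_h(h)$ is a polynomial map from $\ft$ to $\sum_{\gamma\in\Phi^\pm}Ae_\gamma$. So its values on $\ft_\Z$ lie in $\sum_{\gamma\in\Phi^\pm}\cF_{O(1)}e_\gamma$. Each factor of $P_h(t)$ lies in the closed set $c+\Q_p+\lambda(\ft_{\Q_p})$, which does not contain $0$. Hence $|P_h(t)|$ is bounded below, and
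\[1\in A(h-t)+\sum_{\gamma\in\Phi^\pm}\cF_{O(1)}e_\gamma.\]
If $y$ has weight $\mu$, then $(h-t-h(\mu))y=y(h-t)$. Applying the above with $t+h(\mu)$ in place of $t$ therefore gives $y\in A(h-t)+\sum\cF_{O(1)}e_\gamma y$. After $k$ iterations we obtain $1\in A(h-t)+\sum_y\cF_{O(k)}y$, where $y$ runs over the $(\pm h_1)$-words of length $k$. Now take $k=s_{h_1}L$ and use (\ref{Words}).

(b) Since $r\geq 2$, we can fix a non-zero $\eta\in\ft_\Z$ with $\eta(\alpha)=0$. Put $s:=s_\eta/2$ and $P(X):=\prod_w(X+s-\lambda(w\eta))$, so that $P(\eta)\in\sum_{\gamma\in\Phi_\eta}\cF_{O(1)}e_\gamma$ by Lemma \ref{CassOsb}. We claim that
\[P(\eta)P(\eta+1)\cdots P(\eta+k-1)\in\sum_y\cF_{O(k)}y,\]
where $y$ runs over the $\eta$-words of length at most $k$ and degree at least $k$. Indeed, if $y$ has degree $k'\geq k$, then $yP(\eta+k)=P(\eta+k-k')y$. This always lies in $\cF_{O(1)}y$, and it lies in $\sum\cF_{O(1)}e_\gamma y$ when $k'=k$. The claim follows by induction on $k$.

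Take $k=s_\eta L$ and define
\[f_w(X):=\prod_{j=0}^{k-1}(X-\lambda(w\eta)+s+j),\qquad g_w(X):=\prod_{j=0}^{k-1}(X-\lambda(w\eta)-s-j).\]
By the claim for $\eta$ and for $-\eta$, together with (\ref{Words}), both $\prod_wf_w(\eta)$ and $\prod_wg_w(\eta)$ lie in $\sum_{\gamma\neq\pm\alpha}\cF_{O(k)}e_\gamma^L$.

Fix $w,w'\in W$. The number $\epsilon:=\lambda(w'\eta-w\eta)$ is either zero or outside $\Q_p$. The derivative of $f_wg_{w'}$ at any of its roots has the form
\[\pm\, j!\,(k-1-j)!\prod_{i=0}^{k-1}(\epsilon+s_\eta+j+i)\quad\mbox{with}\quad 0\leq j<k.\]
In both cases this is non-zero, with $p$-adic valuation at most $O(k)$. The partial fraction expansion of $1/f_wg_{w'}$ therefore gives
\[1=a(\eta)f_w(\eta)+b(\eta)g_{w'}(\eta)\]
for some polynomials $a,b$ with $a(\eta),b(\eta)\in\cF_{O(k)}$. Multiply these identities over all pairs $(w,w')$ and expand. A term that omits some $f_w$ contains every $g_{w'}$. Hence $1\in\cF_{O(k)}\prod_wf_w(\eta)+\cF_{O(k)}\prod_wg_w(\eta)$.
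\end{proof}

\begin{prop}\label{Cosets}
Let $h\in\ft_\Z$ be positive on $\Phi^+$, and let $\Lambda$ be a subgroup of finite index in $Q_h:=\ker(h:Q\to\Z)$. Let $N$ be a non-zero $Q$-graded $A$-module such that $h$ acts on $N_\mu$ by $c+h(\mu)$. Then $N_{\mu+\Lambda}\neq 0$ for every $\mu\in Q$.
\end{prop}
\begin{proof}
Passing to a subquotient, we may assume that $N$ has no proper non-zero graded submodule. The $e_\gamma$-power torsion in $N$ is a graded submodule, so each $e_\gamma$ acts either injectively or locally nilpotently. By Lemma \ref{Bezout}(a), there are $\alpha\in\Phi^+$ and $\beta\in\Phi^-$ such that $e_\alpha$ and $e_\beta$ act injectively. Some combination of $\alpha$ and $\beta$ with positive integer coefficients lies in $\Lambda$. Hence $\Lambda':=\Lambda+\N\alpha+\N\beta$ is a subgroup of finite index in $Q$. By the injectivity of $e_\alpha$ and $e_\beta$, it suffices to show that $N_{\mu+\Lambda'}\neq 0$ for every $\mu$.

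Extend scalars to $\overline K$. As $\lambda$ is non-integral on every coroot, the Verma modules over $A$ are simple. They are also faithful, so $A$ is a simple ring by Duflo's theorem \cite{Duflo}. Its units are scalars, because its associated graded ring is the coordinate ring of the nilpotent cone. The finite group $\Xi:=\Hom(Q/\Lambda',\overline K^\times)$ acts faithfully on $A$, and therefore by outer automorphisms. So the skew group ring $A\rtimes\Xi$ is simple \cite[Proposition 7.8.12]{MR}, and it acts faithfully on $N$. In particular, no primitive idempotent of $\overline K[\Xi]$ kills $N$. The images of these idempotents are the spaces $N_{\mu+\Lambda'}$.
\end{proof}

\subsection{Completion and localisation}\label{Loc}
Let $A_n:=U_n/U_n\ker\chi_\lambda$, with the quotient norm $\|\cdot\|_n$, and let $A_\infty:=\varprojlim A_n$. Every $x\in A_n$ is the convergent sum of its weight components $x_\mu$, and $\|x\|_n=\max_\mu\|x_\mu\|_n$. Elements of $\cF_k$ have norm at most $p^{(n+1)k}$. A PBW monomial of weight $\mu$ has degree at least $|\mu|$, so
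\begin{equation}\label{Decay}
\|x_\mu\|_n\leq p^{-(m-n)|\mu|}\,\|x\|_m\quad\mbox{for all $m>n$ and $x\in A_m$.}
\end{equation}
As $K$ is locally compact, bounded subsets of $A_m$ have relatively compact image in $A_n$.

The next lemma is the binomial operator argument of \cite[Lemma 4.4.8 and Proposition 4.4.9]{AW23}, in the form that we need.

\begin{lem}\label{Project}
Let $B$ be a Banach space which is the completed orthogonal sum of subspaces $B_i$. Let $T$ act on $B_i$ by a scalar $t_i\in\Z_p$, where the $t_i$ are pairwise distinct. Then a closed $T$-stable subspace of $B$ contains the components of each of its elements.
\end{lem}
\begin{proof}
The subspace is stable under the operators $\binom Tj$. By Mahler's theorem it is stable under $f(T)$ for every continuous $f:\Z_p\to K$. If $f_j$ is the characteristic function of $t_i+p^j\Z_p$, then $f_j(T)x$ converges to the $i$-th component of $x$.
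\end{proof}

Let $X$ be the flag scheme over $R$. It is covered by the Weyl translates $X_w$ of the big cell. Each $X_w$ is an affine space with coordinates $x_1,\ldots,x_d$ whose weights $\beta_1,\ldots,\beta_d$ form a positive system. Let $\cD$ be a sheaf of twisted differential operators on $X_K$ with $\Gamma(X_K,\cD)=A$. Because $\lambda$ is non-integral on every coroot, the theorem of Beilinson and Bernstein \cite{BB} says that $\Gamma$ is exact and faithful on quasi-coherent $\cD$-modules. The same holds for every twist of $\cD$ by a line bundle.

We identify $D_w:=\cD(X_{w,K})$ with the Weyl algebra $K[x,\partial]$, compatibly with the $Q$-gradings. Each $\xi\in\fg$ then becomes the sum of its vector field and a polynomial. Writing $\theta_i:=x_i\partial_i$, an element $t\in\ft$ becomes
\begin{equation}\label{Euler}
\sum_i t(\beta_i)\theta_i+\omega_w(t)\quad\mbox{with}\quad\omega_w\in W\lambda+\tfrac12Q,
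\end{equation}
because $1\in K[x]$ is a highest weight vector for a suitable Borel subalgebra.

Let $\cD_n^\circ$ be the sheaf of subrings of $\cD$ on $X$ generated by $\cO_X$ and $p^n\cL$. Let $\h\cD_n^\circ$ be its $p$-adic completion, and $\h\cD_n:=\h\cD^\circ_n[1/p]$. We choose $n_0$ so large that the following hold for all $n\geq n_0$:
\begin{itemize}
\item $\cD^\circ_n(X_w)=R[x,p^n\partial]$ for every $w$, and $|c|<p^n$;
\item $\cD_n^\circ/\pi$ is the symmetric algebra of the tangent sheaf of the special fibre, and $p^n\xi$ reduces to the vector field of $\xi$ for every $\xi\in\cL$.
\end{itemize}
Thus $\h D_{w,n}:=\h\cD_n(X_w)$ is the Tate--Weyl algebra $K\langle x,p^n\partial\rangle$. It is Noetherian and its norm is multiplicative.

\begin{prop}\label{BBhat}
Let $n\geq n_0$.
\be
\item We have $\Gamma(\h\cD_n)=A_n$. In particular, $A_n$ embeds in $\h D_{w,n}$. This holds for any $\lambda$ and in any rank.
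\item The functor $\Gamma$ is exact on coherent $\h\cD_n$-modules.
\ee
\end{prop}
\begin{proof}
For very good $p$ this is part of the localisation theorem of \cite[\S 6]{AW13}. The following argument, which goes back to Noot-Huyghe \cite{NH}, works for all $p$. Let $\cE$ be a line bundle on $X$. The moment map $T^\ast X\to\cL^\ast$ is projective, so the cohomology of $\mathrm{gr}(\cD_n^\circ\otimes\cE)$ is finitely generated over $\Sym\cL$. Hence each $H^i(X,\cD_n^\circ\otimes\cE)$ is finitely generated over $U(p^n\cL)$, and has bounded $p$-torsion. Completing the \v Cech complex gives
\[H^i(\h\cD_n\otimes\cE)=U_n\otimes_{U(\fg)}H^i(X_K,\cD\otimes\cE).\]
This proves (a), and for our generic $\lambda$ these groups vanish when $i>0$.

Let $\cN$ be a coherent $\h\cD_n^\circ$-module without $p$-torsion. By Serre's theorems for the moment map, if $\cE$ is ample enough then $\cE\otimes\cN/\pi$ has no $H^1$ and is generated on the cotangent bundle by finitely many global sections. These sections lift to $\cE\otimes\cN$. So $\cN$ is a quotient of a finite sum of copies of $\h\cD_n^\circ\otimes\cE^{-1}$. Descending induction on $i$ gives $H^i(\cN[1/p])=0$ for all $i>0$.
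\end{proof}

\subsection{A simple bimodule}\label{BimSect}
Put $\cH:=h_1+p\,\ft_{\Z_p}$.

\begin{defn}
An element $h\in\cH$ is \emph{balanced} if $h\in\ft_\Z$ and $0<h(\alpha)\leq 2h(\beta)$ for all simple roots $\alpha,\beta$. It is \emph{irrational} if $h:Q\to\Z_p$ is injective.
\end{defn}

Both kinds of element are dense in $\cH$. \textbf{Until the end of \S\ref{CompactSect}, we fix a balanced $h$ and an integer $n\geq n_0$, and we put $\ell:=h-c$.} In this subsection, $\Lambda$ is a subgroup of finite index in $Q_h$, and $\h D_w:=\h D_{w,n}$.

\begin{lem}\label{LocalBim}
Let $J$ be a left ideal of $\h D_w$ which strictly contains $\h D_w\ell$ and satisfies $J\,(D_w)_\Lambda\subseteq J$. Then $J=\h D_w$.
\end{lem}
\begin{proof}
By (\ref{Euler}) we have $\ell=\sum k_i\theta_i-c'$, where $c'\notin\Q_p$ and the $k_i=h(\beta_i)$ are non-zero integers, at least one of which is prime to $p$. Let $B$ be the Tate algebra $K\langle p^n\theta_1,\ldots,p^n\theta_d\rangle$. Then $B/B\ell$ is a Tate algebra in $d-1$ variables.

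For $\alpha\in\Z^d$, let $z_\alpha$ be the product of the $x_i^{\alpha_i}$ with $\alpha_i>0$ and the $\partial_i^{-\alpha_i}$ with $\alpha_i<0$. Then $\h D_w$ is the completed orthogonal sum of the spaces $z_\alpha B$. We have $f(\theta)z_\alpha=z_\alpha f(\theta+\alpha)$ for $f\in B$, and
\[q_\alpha:=z_{-\alpha}z_\alpha=\prod_{\alpha_i>0}(\theta_i+1)\cdots(\theta_i+\alpha_i)\prod_{\alpha_i<0}\theta_i(\theta_i-1)\cdots(\theta_i+\alpha_i+1).\]
The ideal $J$ is stable under every $\ad\theta_i$. Applying Lemma \ref{Project} to a suitable $\Z_p$-linear combination of these, we find $z_\alpha f\in J$ with $f\in B\setminus B\ell$. Then $g:=q_\alpha f$ lies in $J\cap B$, and not in the prime ideal $B\ell$.

Suppose that $J\cap B$ has a common zero $\nu\in\overline K^d$. Since $\ell(\nu)=0$, some $\nu_j$ is not an integer. For $i\neq j$, put $\epsilon_i:=-1$ if $\nu_i$ is a negative integer, and $\epsilon_i:=1$ otherwise. Fix a sufficiently divisible integer $N>0$. Given $(m_i)_{i\neq j}\in\N^{d-1}$, define $\alpha$ by $\alpha_i=\epsilon_iNm_i$ for $i\neq j$ and $\sum k_i\alpha_i=0$. Then $\alpha\in\Z^d$, the weight of $z_\alpha$ lies in $\Lambda$, and $q_\alpha(\nu)\neq 0$. Now
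\[q_\alpha(\theta)\,g(\theta+\alpha)=z_{-\alpha}\,g\,z_\alpha\in J\cap B,\]
so $g(\nu+\alpha)=0$. By continuity this persists for all $(m_i)\in\Z_p^{d-1}$. Hence $g$ vanishes on the polydisc $\ell=0$, which contradicts $g\notin B\ell$. So $J\cap B=B$.
\end{proof}

\begin{thm}\label{Bimodule}
Let $I$ be a left ideal of $A_n$ which strictly contains $A_n\ell$ and satisfies $IA_\Lambda\subseteq I$. Then $I=A_n$.
\end{thm}
\begin{proof}
Fix $w$, and let $Z$ be the divisor $X_K\setminus X_{w,K}$. For $k\geq 0$, consider the graded subspaces
\[P^k:=\Gamma(X_K,\cD\cdot\cO(kZ))\quad\mbox{and}\quad T^k:=\Gamma(X_K,\cO(-kZ)\cdot\cD)\]
of $D_w$. They satisfy $P^kT^k\subseteq A$ and $\bigcup_kP^k=D_w$. We claim that the graded module
\[N:=D_w/(D_w\ell+D_wT^k_\Lambda)\]
is zero. Let $\cN$ be the image of $\cD$ in the direct image of $N$ on $X_K$. The sheaf $\cO(-kZ)\otimes\cN$ is a module over $\cD':=\cO(-kZ)\cdot\cD\cdot\cO(kZ)$. As $\Gamma$ is exact on $\cD'$-modules, its space of global sections $N'$ is the image of $T^k$ in $N$. In particular $N'_\Lambda=0$. On the other hand, $N'$ is a graded module over $\Gamma(\cD')=A^{\lambda'}$ on which $h$ acts in degree $\mu$ by $c'+h(\mu)$, where $(\lambda',c')$ is a rational translate of $(\lambda,c)$. Proposition \ref{Cosets} for $(\lambda',c')$ gives $N'=0$. Hence $\cN=0$, which proves the claim.

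Suppose that $I\not\subseteq\h D_w\ell$. Lemma \ref{LocalBim} applies to the left ideal $\h D_wI\,(D_w)_\Lambda$, so $1\in\h D_wIP^k_\Lambda$ for some $k$. Therefore
\[T^k_\Lambda\subseteq\h D_wIP^k_\Lambda T^k_\Lambda\subseteq\h D_wIA_\Lambda=\h D_wI,\]
and the claim gives $\h D_wI=\h D_w$.

So on each chart, $\h\cD_nI$ equals either $\h\cD_n\ell$ or $\h\cD_n$. These two sheaves differ on the intersection of any two charts, since $p^n\ell$ reduces to a non-zero vector field, which is not a unit of the symmetric algebra. Hence the same alternative holds on every chart. The first would give $I\subseteq\Gamma(\h\cD_n\ell)=A_n\ell$. So $\h\cD_nI=\h\cD_n$, and $I=A_n$ by Proposition \ref{BBhat}.
\end{proof}

\section{Approximation by conjugation}\label{Conj}

Let $E:=A_{Q_h}$ be the centraliser of $h$ in $A$, and write $\|\cdot\|$ for $\|\cdot\|_n$. For $x\in A_n^2$ and $h'\in\cH$, define
\[\langle x\rangle_{h'}:=A_n^2(h'-c)+\sum_{\mu\in Q}A_nx_\mu.\]
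A submodule of $A_n^2$ containing $A_n^2(h'-c)$ is stable under $\ad h'$. So by Lemma \ref{Project},
\begin{equation}\label{Irr}
\langle x\rangle_{h'}=A_n^2(h'-c)+A_nx\quad\mbox{whenever $h'$ is irrational.}
\end{equation}
Our first goal is to find a single $u\in\GL_2(E)$ such that $\langle xu\rangle_h=A_n^2$ for all $x$ in a given compact set.

\subsection{A single relation}

\begin{prop}\label{Single}
For every $y\in A_n\setminus A_n\ell$ there is $b\in E$ such that
\[A_n\ell+\sum_{\nu\in Q}A_n(yb)_\nu=A_n.\]
\end{prop}
\begin{proof}
Let $N:=\sum_\nu A_ny_\nu$. This left ideal is finitely generated, and $y_\nu\to0$. By the open mapping theorem there is a finite set $\Sigma\subset Q$ such that each $y_\tau$ with $\tau\notin\Sigma$ is a left linear combination of the $y_\nu$, $\nu\in\Sigma$, with coefficients of norm less than $1$.

Call a finite family of elements $b_j\in A_{\mu_j}$ with $\mu_j\in Q_h$ \emph{separated} if $\mu_i-\mu_j\notin\Sigma-\Sigma$ for $i\neq j$. For such a family put $b:=\sum b_j$. If $\nu\in\Sigma$, then
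\[(yb)_{\nu+\mu_j}=y_\nu b_j+\sum_{i\neq j}y_{\nu+\mu_j-\mu_i}b_i,\]
and none of the weights $\nu+\mu_j-\mu_i$ lies in $\Sigma$. So the elements $(yb)_{\nu+\mu_j}$ are obtained from the elements $y_\nu b_j$ by applying a square matrix over $A_n$ at distance less than $1$ from the identity. This matrix is invertible, whence
\[\sum_jNb_j\subseteq\sum_\nu A_n(yb)_\nu.\]

Choose a separated family for which $S:=A_n\ell+\sum_jNb_j$ is maximal. It remains to show that $S=A_n$. By maximality, $NA_\mu\subseteq S$ for all but finitely many $\mu\in Q_h$. As $Q_h$ is infinite, it has a subgroup $\Lambda$ of finite index and a coset $\mu+\Lambda$ which avoids these exceptions. Theorem \ref{Bimodule} gives $A_n\ell+NA_\Lambda=A_n$. Multiplying on the right by $A_{\mu+\Lambda}$, which commutes with $\ell$, shows that $A_{\mu+\Lambda}\subseteq S$. Finally, $A/(A\ell+AA_{\mu+\Lambda})=0$ by Proposition \ref{Cosets}, so $1\in S$.
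\end{proof}

\subsection{Generators of large weight}
We will combine the elements $b$ of Proposition \ref{Single} for different $y$ by moving them far apart in the root lattice. It is essential that the constant in the next result does not depend on $h$.

\begin{prop}\label{Far}
There is an integer $\kappa\geq 1$, depending only on $\fg$, $\lambda$ and $c$, with the following property. For arbitrarily large $L$ there are finitely many $y_i,z_i\in\cF_{\kappa L}$ such that
\be
\item $1-\sum_iy_iz_i\in A\ell$, and
\item $z_i$ has weight $\mu_i\in Q_h$, where $|\mu_i|\geq L$, and $|\mu_i-\mu_j|\geq L$ for $i\neq j$.
\ee
\end{prop}
\begin{proof}
Implied constants will not depend on $h$ or $L$. Call an ordered pair of roots $(\gamma,\delta)$ \emph{mixed} if they have opposite signs and $\gamma\neq-\delta$. Number the mixed pairs from $1$ to $s$. Let $h_\ast$ be the least value of $h$ on $\Phi^+$; because $h$ is balanced, $1\leq|h(\gamma)|_\infty/h_\ast=O(1)$ for every root $\gamma$. Let $L$ be divisible by every $h(\gamma)$, and let $B$ be a positive integer. If $(\gamma,\delta)$ is the $i$-th mixed pair, put
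\[z_i:=e_\gamma^ae_\delta^b,\quad\mbox{where}\quad a:=\frac{B^iLh_\ast}{|h(\gamma)|_\infty}\quad\mbox{and}\quad b:=\frac{B^iLh_\ast}{|h(\delta)|_\infty}.\]
Its weight $\mu_i$ lies in $Q_h$. Since $\gamma$ and $\delta$ are linearly independent, $|\mu_i|/B^iL$ lies between two positive constants depending only on $\fg$. So (b) holds for a suitable $B=O(1)$. All the exponents $a,b$ are at most $L_0:=B^sL=O(L)$.

Applying Lemma \ref{Bezout}(a) twice and then Lemma \ref{Bezout}(b), we obtain
\[1\in A\ell+\sum\cF_{O(L)}\,e_{\gamma_3}^{16L_0}e_{\gamma_2}^{4L_0}e_{\gamma_1}^{L_0},\]
where the sum is over $\gamma_1\in\Phi^+$, $\gamma_2\in\Phi^-$ and $\gamma_3\neq\pm\gamma_1$. For each such triple there are $j>k$ such that $(\gamma_j,\gamma_k)$ is mixed. Indeed, either $(\gamma_2,\gamma_1)$ is mixed, or $\gamma_2=-\gamma_1$ and $\gamma_3$ forms a mixed pair with one of them.

For a root vector $e$ we have $(\ad e)^4\fg=0$, so $(\ad e)^j\cF_D=0$ for $j>3D$. The identity $e^ty=\sum_j\binom tj(\ad e)^j(y)\,e^{t-j}$ gives
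\[e^t\cF_D\subseteq\cF_{D+t}\,e^a\quad\mbox{whenever}\quad t\geq a+3D.\]
We apply this with $(t,D)=(L_0,0)$, $(4L_0,L_0)$ and $(16L_0,5L_0)$. It follows that the displayed triple product lies in $\cF_{21L_0}\,e_{\gamma_j}^ae_{\gamma_k}^b$ for all $j>k$ and all $a,b\leq L_0$. In particular it lies in $\cF_{21L_0}z_i$ for some $i$, which proves (a).
\end{proof}

\subsection{Compact sets of relations}\label{CompactSect}
Put $\sigma:=3(n+1)\kappa$. This integer does not depend on $h$.

\begin{defn}
A subset $\cK$ of $A_n^2$ is \emph{tame} if it is compact and there is a constant $C$ such that $\|x_\mu\|\leq Cp^{-\sigma|\mu|}$ for all $x\in\cK$ and $\mu\in Q$.
\end{defn}

Right multiplication by a matrix in $M_2(A)$ preserves tameness, because such a matrix involves only finitely many weights. The \emph{weak topology} on $A_n^2$ is the coarsest one for which all the maps $x\mapsto x_\mu$ are continuous. Writing $x=(x',x'')$, we define
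\[\begin{array}{ll}
\cV':=\{x:x'\notin A_n\ell\},&\cW':=\{x:\mathrm{dist}((1,0),\langle x\rangle_h)<1\},\\[2pt]
\cV'':=\{x:x''\notin A_n\ell\},&\cW'':=\{x:\mathrm{dist}((0,1),\langle x\rangle_h)<1\}.
\end{array}\]
These four sets are weakly open, since membership is witnessed by finitely many components. As $A_n\ell$ is a proper graded left ideal, $\cW''\subseteq\cV''$. If $x\in\cW'\cap\cW''$, then $\langle x\rangle_h$ contains the rows of an invertible matrix and so equals $A_n^2$.

\begin{lem}\label{Move}
Let $\cK\subseteq\cV'$ be tame. Let $\cK_1,\ldots,\cK_t$ be tame sets contained in weakly open sets $\cU_1,\ldots,\cU_t$ respectively. Then there is an upper unitriangular $u\in\GL_2(E)$ such that $\cK u\subseteq\cW''$ and $\cK_ju\subseteq\cU_j$ for all $j$.
\end{lem}
\begin{proof}
Suppose first that there are $b\in E$, a finite set $\Sigma\subset Q$ and a constant $C$ such that for every $x\in\cK$ we can write
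\begin{equation}\label{Uniform}
1\equiv\sum_{\nu\in\Sigma}r_\nu\,(x'b)_\nu\pmod{A_n\ell}\quad\mbox{with}\quad\|r_\nu\|\leq C.
\end{equation}
For $L$, $y_i$ and $z_i$ as in Proposition \ref{Far}, put
\[u_L:=\begin{pmatrix}1&b\sum_iz_i\\0&1\end{pmatrix},\quad\mbox{so that}\quad(xu_L)_\tau=x_\tau+\sum_i\bigl(0,(x'b)_{\tau-\mu_i}z_i\bigr).\]
The norms of $y_i$ and $z_i$ are at most $p^{\sigma L/3}$. For fixed $\tau$, we therefore have $\|(xu_L)_\tau-x_\tau\|=O(p^{-2\sigma L/3})$, uniformly on any tame set. By compactness, $\cK_ju_L\subseteq\cU_j$ for large $L$. For $x\in\cK$ and $\nu\in\Sigma$, the same formula and Proposition \ref{Far}(b) give
\[(xu_L)_{\nu+\mu_i}=\bigl(0,(x'b)_\nu z_i\bigr)+O(p^{-2\sigma L/3}).\]
Since each $z_i$ commutes with $\ell$, it follows from (\ref{Uniform}) and Proposition \ref{Far}(a) that
\[\sum_{i,\nu}y_ir_\nu\,(xu_L)_{\nu+\mu_i}\equiv(0,1)+O(p^{-\sigma L/3})\pmod{A_n^2\ell},\]
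uniformly on $\cK$. Hence $\cK u_L\subseteq\cW''$ for large $L$.

In general, Proposition \ref{Single} gives a relation (\ref{Uniform}) at each point of $\cK$. Since elements near $1$ have inverses of norm at most $1$, the same $b$, $\Sigma$ and $C$ work in a neighbourhood of that point. So $\cK$ is a finite union of compact sets to which the first paragraph applies. We treat these one at a time. At each step we add the pieces already treated, paired with the weakly open set $\cW''$, to the list $(\cK_j,\cU_j)$. The matrices used do not change $x'$, so (\ref{Uniform}) remains valid on the remaining pieces. The product of these matrices is the required $u$.
\end{proof}

\begin{thm}\label{Spread}
Let $\cK$ be a tame set disjoint from $A_n^2\ell$. Then there is $u\in\GL_2(E)$ such that $\langle xu\rangle_h=A_n^2$ for all $x\in\cK$.
\end{thm}
\begin{proof}
Write $\cK=\cK'\cup\cK''$ with compact sets $\cK'\subseteq\cV'$ and $\cK''\subseteq\cV''$. By Lemma \ref{Move} we can move $\cK'$ into $\cW''\subseteq\cV''$ while keeping $\cK''$ in $\cV''$. By the same lemma with the two coordinates exchanged, we can then move all of $\cK$ into $\cW'\subseteq\cV'$. A third application moves it into $\cW''$ while keeping it in $\cW'$.
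\end{proof}

\subsection{The Baire category argument}
We now allow $h$ and $n$ to vary. The following definition makes sense for any Lie algebra $\fg$ with a lattice $\cL$.

\begin{defn}
A finitely presented $\wU(\fg)$-module $M$ is \emph{strongly simple of dimension $\delta$} if for all sufficiently large $n$,
\be
\item $M_n$ is non-zero and pure of dimension $\delta$, and
\item there is $m>n$ such that every element of $M_m$ maps either to zero or to a generator of $M_n$.
\ee
\end{defn}

Such a module is topologically simple, as each non-zero element generates $M_n$ for all large $n$.

\begin{thm}\label{MainLie}
There is $a\in M_2(A_\infty)$ such that $M:=A_\infty^2/A_\infty^2a$ is strongly simple of dimension $2d-1$.
\end{thm}
\begin{proof}
Take the closure in the Fr\'echet space $M_2(A_\infty)$ of
\[\{u(h-c)u^{-1}:u\in\GL_2(A),\ h\in\cH\},\]
and let $\cX$ be its open and closed subset defined by $\|a-(h_1-c)\|_{n_0}<p^{n_0}$. This is a non-empty complete metrisable space.

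Fix $n\geq n_0$ and put $m:=n+\sigma$. Fix also an integer $N\geq 1$, and let $\mathcal B$ be the closure in $A_n^2$ of the ball of radius $N$ in $A_m^2$. It is tame by (\ref{Decay}). Let $\cX_{n,N}$ be the set of $a\in\cX$ such that every $x\in\mathcal B$ satisfies
\begin{equation}\label{Alt}
\mathrm{dist}(x,A_n^2a)<1/N\quad\mbox{or}\quad A_n^2a+A_nx=A_n^2.
\end{equation}
Both conditions are open in $(a,x)$, and $\mathcal B$ is compact, so $\cX_{n,N}$ is open in $\cX$.

To prove that it is dense, it suffices to approximate an element $a_0=u_0(h-c)u_0^{-1}$ of $\cX$ with $h$ balanced. The set
\[\cK:=\{x\in\mathcal B:\mathrm{dist}(x,A_n^2a_0)\geq 1/N\}\]
is open and closed in $\mathcal B$, because the norm is ultrametric. The set $\cK u_0$ is tame and disjoint from $A_n^2(h-c)$. Theorem \ref{Spread} gives $u\in\GL_2(A)$, commuting with $h$, such that $v:=u_0u$ satisfies $\langle xv\rangle_h=A_n^2$ for all $x\in\cK$. The condition $\langle xv\rangle_{h'}=A_n^2$ is open in $(h',x)$. So it holds on all of $\cK$ whenever $h'$ is close enough to $h$. Take such an $h'$ which is irrational, and put $a:=v(h'-c)v^{-1}$. By (\ref{Irr}),
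\[A_n^2a+A_nx=\langle xv\rangle_{h'}\,v^{-1}=A_n^2\quad\mbox{for all }x\in\cK.\]
As $h'\to h$, the matrix $a$ converges in $M_2(A_\infty)$ to $v(h-c)v^{-1}=a_0$. So for $h'$ close to $h$ we have $a\in\cX$, and the first condition in (\ref{Alt}) holds on the compact set $\mathcal B\setminus\cK$. Hence $\cX_{n,N}$ is dense.

By Baire's theorem, there is an $a$ lying in every $\cX_{n,N}$. Let $x\in A_m^2$ have non-zero image in $M_n$. Then $x$ has positive distance from the closed submodule $A_n^2a$. Taking $N$ large in (\ref{Alt}) shows that $x$ generates $M_n$.

It remains to compute the dimension. For $n\geq n_0$ we have $A_n\subseteq\h D_{w,n}\subseteq\h D_{w,n_0}$ by Proposition \ref{BBhat}(a). The matrix $p^{n_0}a$ has entries in the unit ball of $\h D_{w,n_0}$. Its reduction is the scalar matrix given by the vector field of $h_1$, which is a non-constant element of a polynomial ring. So $a$ is not left invertible in $M_2(A_n)$, and it is not a zero-divisor on either side. Thus $M_n\neq 0$, and $\Ext^j_{A_n}(M_n,A_n)=0$ for $j\neq 1$. The $r$ standard generators of $\ker\chi_\lambda$ form a central regular sequence in $U(\fg)$, and hence in its flat extension $U_n$. Rees' lemma gives $\Ext^j_{U_n}(M_n,U_n)=0$ for $j\neq r+1$. As $U_n$ is Auslander regular, $M_n$ is pure \cite[Proposition 3.2(b)]{DPS}, of dimension $\dim\fg-r-1=2d-1$.
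\end{proof}

\section{Representations of \texorpdfstring{$p$}{p}-adic groups}

\subsection{Parabolic induction}
\textbf{From now on $\fg$ is a split reductive Lie algebra over $K$.} Let $\fp=\fl\oplus\fn$ be a standard parabolic subalgebra, with opposite nilradical $\fn^-$. Write $\fl=\fz\oplus\fl'$, where $\fz$ is the centre and $\fl'=[\fl,\fl]$. We take $\cL$ to be a direct sum of lattices in $\fn^-$, $\fz$, $\fl'$ and $\fn$, where the lattice in $\fl'$ is the one from \S\ref{Generic}.

\begin{prop}\label{Verma}
Let $M$ be a strongly simple $\wU(\fl')$-module of dimension $\delta$ with infinitesimal character $\chi_\lambda$. Let $\fn$ act on $M$ by zero, and let $\fz$ act by a character $\zeta$. Suppose that $\lambda+\zeta$ takes no rational value on a non-zero rational combination of the coroots of $\fg$. Then $\Delta:=\wU(\fg)\otimes_{\wU(\fp)}M$ is strongly simple of dimension $\delta+\dim\fn$.
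\end{prop}
\begin{proof}
For a subquotient $N$ of $M_n$, put
\[\Delta(N):=U_n(\fg)\otimes_{U_n(\fp)}N=U_n(\fn^-)\h\otimes N.\]
This construction is exact, and $\Delta_n=\Delta(M_n)$. Reducing a lattice modulo $\pi$ shows that $\Dim\Delta(N)=\Dim N+\dim\fn$. The infinitesimal character of $\Delta(N)$ is $\chi_{\tilde\lambda}$, where $\tilde\lambda:=\lambda+\zeta+\rho_\fn$ and $\rho_\fn$ is the half-sum of the roots of $\fn$.

Choose $\eta\in\fz$ in the rational span of the coroots, with positive integer eigenvalues on $\fn$. Then $\Delta(N)$ is the completed orthogonal sum of the eigenspaces $\Delta(N)_k$, $k\geq 0$, on which $\eta$ acts by $\zeta(\eta)-k$, and $\Delta(N)_0=N$. If a non-zero vector of $\Delta(N)_k$ is killed by $\fn$, then Lemma \ref{CassOsb} gives $\tilde\lambda(\eta-w\eta)=k$ for some $w\in W$. By our hypothesis, this forces $k=0$.

Let $P$ be a submodule of $\Delta_n$ and put $N:=P\cap M_n$. By Lemma \ref{Project}, the submodule $P/\Delta(N)$ of $\Delta(M_n/N)$ contains the components of its elements. Its component of degree $0$ vanishes, and its non-zero component of least degree would be killed by $\fn$. Hence $P=\Delta(N)$.

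It follows that $\Delta_n$ is pure of dimension $\delta+\dim\fn$. It also follows that a submodule of $\Delta_m$ with non-zero image in $\Delta_n$ contains an element of $M_m$ with non-zero image in $M_n$. For a suitable $m$, any such element generates $M_n$, and therefore generates $\Delta_n$.
\end{proof}

\subsection{Existence of irreducible subquotients}
Let $\fg=\Lie(\G)\otimes_FK$, and let $H$ be a compact open subgroup of $\G(F)$ which stabilises a lattice $\cL$ in $\fg$. By \cite[\S 6.2 and Theorem 6.5.1]{Ard}, there is a Fr\'echet--Stein presentation
\[D(H)=\varprojlim S_n,\qquad S_n=U_n\rtimes_{H_n}H.\]
Here $(H_n)$ is a decreasing chain of open normal subgroups of $H$, and $S_n$ is the quotient of the skew group ring $U_n\rtimes H$ in which each $g\in H_n$ is identified with $\exp(\log g)\in U_n$. It is a crossed product of $U_n$ with the finite group $H/H_n$. A finitely generated $S_n$-module has the same dimension over $S_n$ as over $U_n$ \cite[Lemma 8.8]{ST}.

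We will use the following result \cite[Lemma 5.1.6 and Theorem 5.1.8]{AW23}. If $m\geq n$ and $P$ is an $S_m$-module, then the finite group $H_n/H_m$ acts $U_n$-linearly on $U_n\otimes_{U_m}P$, and the module of coinvariants is $S_n\otimes_{S_m}P$. Since $K$ has characteristic zero,
\begin{equation}\label{Summand}
S_n\otimes_{S_m}P\quad\mbox{is a direct summand of the $U_n$-module}\quad U_n\otimes_{U_m}P.
\end{equation}

\begin{defn}
A coadmissible $D(H)$-module is \emph{$\delta$-unmixed} if all its non-zero coadmissible subquotients have dimension $\delta$.
\end{defn}

This property passes to coadmissible subquotients and to finite direct sums.

\begin{prop}\label{Unmixed}
Let $M$ be a strongly simple $\wU(\fg)$-module of dimension $\delta$. Then $\cM:=D(H)\otimes_{\wU(\fg)}M$ is non-zero and $\delta$-unmixed.
\end{prop}
\begin{proof}
The $U_m$-module $\cM_m$ is the direct sum of the twists $gM_m$ for $g\in H/H_m$, so $\cM\neq0$. Let $n$ be large, and let $m>n$ be as in the definition of strong simplicity. As $U_n$ is flat over $U_m$, the functor $U_n\otimes_{U_m}-$ sends every submodule of $gM_m$ to $0$ or to $gM_n$. The same then holds for every subquotient.

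Let $\cP$ be a coadmissible subquotient of $\cM$. The $U_m$-module $\cP_m$ has a finite filtration whose factors are subquotients of the modules $gM_m$. So $U_n\otimes_{U_m}\cP_m$ has a finite filtration whose non-zero factors are twists of $M_n$. All its non-zero submodules therefore have dimension $\delta$. By (\ref{Summand}), $\cP_n$ is either zero or of dimension $\delta$.
\end{proof}

Coadmissible modules need not be Noetherian or Artinian, which makes simple subquotients hard to find; compare \cite[\S 3]{Bode}. For unmixed modules they do exist.

\begin{prop}\label{Subquot}
Let $G$ be a locally $F$-analytic group containing $H$ as an open subgroup. Let $V$ be a non-zero admissible representation of $G$ such that $V'$ is $\delta$-unmixed over $D(H)$. Then for some finite extension $K'$ of $K$, the representation $K'\otimes V$ has an absolutely irreducible subquotient of dimension $\delta$.
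\end{prop}
\begin{proof}
Put $\cM:=V'$. The dimension filtration of a coadmissible module $\cP$ induces that of each $\cP_n$ \cite[\S 8]{ST}. So for every coadmissible subquotient $\cP$ of $\cM$, each $\cP_n$ is zero or of dimension $\delta$. Consequently, as $\cN$ runs over a chain of closed submodules of $\cM$, the module $\cN_n$ takes at most $e_\delta(\cM_n)+1$ values. The least of these values, for varying $n$, form a coherent sheaf whose module of global sections is the intersection of the chain.

Fix $n$ with $\cM_n\neq0$. By the above and Zorn's lemma, there is a minimal closed $G$-stable submodule $\cN$ of $\cM$ subject to $\cN_n\neq 0$. Every proper closed $G$-stable submodule of $\cN$ lies in the kernel of the continuous map $\cN\to\cN_n$. So the closure $\cN'$ of their sum lies in this kernel too. Then $\cS:=\cN/\cN'$ is dual to a topologically irreducible subquotient of $V$, and $\cS_n\neq0$.

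Let $K'/K$ be finite. Over $K$, every non-zero $G$-stable coadmissible subquotient of $K'\otimes\cS$ is a finite direct sum of copies of $\cS$. So it has dimension $\delta$, and so does its base change to $S_n$. The length of $K'\otimes\cS$ is therefore at most $e_\delta(\cS_n)$. Choose $K'$ for which this length is largest. The composition factors are then absolutely irreducible.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{ThmA}]
Let $G=\G(F)$, and let $P=LN$ be the group of $F$-points of a minimal parabolic subgroup with Levi factor $\mathbb L$. Take $K$ large enough to split $\mathbb L$. Since $d_{\mathbb L}\geq 2$, the rank of $\fl'$ is at least $2$. Enlarging $K$, choose $\lambda$, $\zeta$ and $c$ so that $1$, $c$ and the values of $\lambda+\zeta$ on the simple coroots of $\fg$ are linearly independent over $\Q_p$. Let $M$ be the $\wU(\fl')$-module given by Theorem \ref{MainLie}. By Proposition \ref{Verma}, the induced module $\Delta$ is strongly simple of dimension
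\[\delta:=\dim\fn+2d_{\mathbb L}-1=d_\G+d_{\mathbb L}-1.\]

As $\mathbb L$ is anisotropic modulo its centre, $L$ has a discrete central subgroup $Z_0$ with $L/Z_0$ compact. So $Y:=G/Z_0N$ is a compact locally $F$-analytic manifold, with commuting actions of $G$ on the left and of $L$ on the right. Let $D(Y)$ be its space of distributions, and define
\[\cM:=D(Y)\otimes_{\wU(\fl)}M.\]
A compact open subgroup of $G$ has finitely many orbits on $Y$, all open, so $D(Y)$ is dual to an admissible representation of $G$. Since $M$ is finitely presented, $\cM$ is the cokernel of a continuous $G$-equivariant map between finite sums of copies of $D(Y)$. Hence $\cM$ is also dual to an admissible representation of $G$.

The $L/Z_0$-torsor $Y\to G/P$ is trivial, because its base is compact and totally disconnected. So for a small compact open subgroup $L_0$ of $L$, the right $\wU(\fl)$-module $D(Y)$ has $D(L_0)$ as a quotient. We have $D(L_0)\otimes_{\wU(\fl)}M\neq 0$ by Proposition \ref{Unmixed}, so $\cM\neq0$.

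Let $\Omega\subseteq G$ be a compact set which maps onto $Y$. Choose a compact open subgroup $H$ so small that $g^{-1}Hg$ stabilises $\cL$ for all $g\in\Omega\cup\{1\}$. Let $g_1,\ldots,g_s\in\Omega$ represent the $H$-orbits on $Y$, and put $H^{(i)}:=g_i^{-1}Hg_i$. The maps $H^{(i)}\to Y$, $g\mapsto g_igZ_0N$, are submersions which together cover $Y$. They induce a surjection $\bigoplus_iD(H^{(i)})\to D(Y)$ of $(D(H),\wU(\fp))$-bimodules, where $H$ acts on the $i$-th summand through its isomorphism with $H^{(i)}$. Hence $\cM$ is a quotient of
\[\bigoplus_{i=1}^sD(H^{(i)})\otimes_{\wU(\fg)}\Delta.\]
So $\cM$ has the same infinitesimal character as $\Delta$, and it is $\delta$-unmixed by Proposition \ref{Unmixed}. Now apply Proposition \ref{Subquot}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmB}]
The Lie algebra of $G$ is that of a connected reductive group $\G$ over $F$. So any sufficiently small open normal subgroup $H$ of $G$ is isomorphic to an open subgroup of $\G(F)$, and stabilises a given lattice $\cL$.

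(b) For large $K$, Theorem \ref{MainLie} gives a strongly simple $\wU(\fg)$-module $M$ of dimension $2d-1$, on which the centre of $\fg$ acts trivially. As a $D(H)$-module, $D(G)\otimes_{\wU(\fg)}M$ is a finite direct sum of twists of $D(H)\otimes_{\wU(\fg)}M$. The result follows from Propositions \ref{Unmixed} and \ref{Subquot}.

(a) Let $V$ be topologically irreducible and admissible. It suffices to find a non-zero $D(H)$-linear map from $V'$ to a coadmissible module of dimension at most $2d-1$, since $V'$ then embeds in the sum of the finitely many $G$-conjugates of that module. In looking for this map we may enlarge $K$, so we assume that $\fg$ is split.

Before any such extension, the continuous $G$-endomorphisms of $V$ are algebraic over $K$ by \cite[Theorem 1.1]{DS}. The group $G$ acts on $Z(\fg)$ through a finite quotient, so an ideal of finite codimension in $Z(\fg)$ kills $V'$. After enlarging $K$, the module $V'$ therefore has a non-zero coadmissible quotient $\cP$ over $D(H)$ with an infinitesimal character $\chi$. Put $D_\chi:=D(H)/D(H)\ker\chi$. As in \cite{DPS}, Rees' lemma shows that a coadmissible $D_\chi$-module has dimension at most $2d$, with equality if and only if it has a non-zero map to $D_\chi$. So we may assume that there is a non-zero map $\phi:\cP\to D_\chi$.

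Each $(D_\chi)_n$ is a finitely generated free right module over the corresponding central reduction $A_n$, which embeds in $\h D_{w,n}$ by Proposition \ref{BBhat}(a). The norm on $\h D_{w,n}$ is multiplicative, and $p^nh_1$ reduces to a non-constant polynomial. Hence $h_1$ is not a zero-divisor in $D_\chi$, and $\bigcap_kD_\chi h_1^k=0$. So $\phi$ induces a non-zero map $\cP\to D_\chi/D_\chi h_1^k$ for some $k$. The target has no non-zero map to $D_\chi$, and therefore has dimension at most $2d-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorC}]
By Theorem \ref{ThmB}(b), $G\times G$ has an absolutely irreducible admissible representation $V$ of dimension $3$. Suppose that $V\cong V_1\h\otimes V_2$ with $V_1$ and $V_2$ admissible. Both factors are topologically irreducible, so they have dimension at most $1$ by Theorem \ref{ThmB}(a). The module $(V')_n=(V_1')_n\h\otimes(V_2')_n$ has a lattice whose reduction is the tensor product of the reductions of lattices in the two factors. Hence $\Dim V\leq 2$, a contradiction.
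\end{proof}

\end{document}
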